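\documentclass[10pt, oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\title{On the Grothendieck--Katz problem for difference equations over polarized endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

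\begin{document}

\maketitle
\begin{abstract}
Let $\varphi$ be a polarized, or more generally int-amplified, endomorphism of a normal complex projective variety, and let $Y\circ\varphi=AY$ be a linear difference system with rational coefficients. We prove that the products of $A$ along the periodic orbits of $\varphi$ are Zariski dense in the Galois group scheme of the system.
This gives analogues of the conjectures of Grothendieck and Katz for such systems, Mahler systems included. It also gives an infinitesimal version of McMullen's multiplier rigidity theorem in every dimension.
\end{abstract}

\section{Introduction}
Grothendieck conjectured that a linear differential equation over a number field has a full set of algebraic solutions when almost all its $p$-curvatures vanish. Katz \cite{Kat} refined this to a conjectural description of the Galois group by the $p$-curvatures.
Both conjectures are open, but Di Vizio \cite{DV} proved their analogues for $q$-difference equations, and Di Vizio and Hardouin \cite{DH} extended her results to more general base fields.
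In this article we solve the corresponding problem for difference equations whose shift is a polarized endomorphism. The simplest example is the Mahler operator $x\mapsto x^{k}$.

We first recall the $q$-difference case. Consider a system $Y(qx)=A(x)Y(x)$ over a number field.
Modulo almost every prime, the map $x\mapsto qx$ has a finite order $m$, and the product $A(q^{m-1}x)\cdots A(qx)A(x)$ plays the role of the $p$-curvature.
These products, taken modulo suitable powers of the primes, detect whether the system has a rational fundamental matrix. Moreover the generic Galois group is the smallest algebraic group containing almost all of them.
For the shift $x\mapsto x+1$ the first statement is false (see \cite{PS}).
An endomorphism $\varphi$ of degree greater than one has infinite order modulo every prime, but it has many periodic points.
For a system $Y\circ\varphi=AY$ and a point $x$ of exact period $m$, we therefore define the curvature at $x$ to be
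\begin{equation*}
\psi(x):=A(\varphi^{m-1}x)\cdots A(\varphi x)A(x).
\end{equation*}
The problem is whether these matrices determine the Galois group.

Earlier work comes from two sides.
For Mahler equations in one variable, Roques \cite{R} proved a rationality criterion which assumes that a full set of algebraic solutions exists modulo almost all primes. Poulet \cite{P} constructed a dense subgroup of the Galois group of a regular singular system from local data and connection matrices.
In hyperbolic dynamics, Liv\v{s}ic \cite{L} proved that a real H\"older cocycle with trivial periodic data is a coboundary, and Kalinin \cite{Kal} proved this for matrix cocycles.
These two theorems do not allow poles, and they give a H\"older solution on a compact invariant set. We need a rational solution on the whole variety.
We know of no earlier description of the Galois group by the curvatures $\psi(x)$, even for Mahler equations.

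Our main result is the following.
Let $X$ be a normal complex projective variety, and let $\varphi:X\to X$ be a morphism such that $\varphi^{*}H-H$ is ample for some ample divisor $H$. For example, $\varphi$ may be any endomorphism of $\PP^{n}$ of degree at least two.
Let $A\in\GL_{r}(\C(X))$ be arbitrary.
Then the pairs $(x,\psi(x))$ are Zariski dense in the Galois group scheme of $A$ (see Theorem \ref{main}).
This is stronger than the analogue of Katz's conjecture, which would only say that the curvatures generate the group.
In particular, the system has a rational fundamental matrix if its curvatures are trivial, either over $\C$ or modulo infinitely many primes (see Corollary \ref{groth}). Also, an irreducible system is determined by the traces of its curvatures (see Corollary \ref{traces}).

We apply this to the multipliers of $\varphi$ itself.
McMullen \cite{Mc} proved that a rational function which is not a flexible Latt\`es map is determined by its multipliers up to finitely many conjugacy classes. Ji and Xie \cite{JX} gave another proof.
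For $\PP^{n}$ the problem is raised in \cite{DS}, and Gauthier, Taflin and Vigny \cite{GTV} proved finiteness on a dense Zariski open subset of the moduli space.
We prove that the traces of the multiplier matrices detect every nontrivial first order deformation of $\varphi$, unless $\varphi$ preserves a rational distribution or a rational connection (see Theorem \ref{rigid}).
In dimension one the exceptions are the power, Chebyshev and Latt\`es maps. We do not classify the exceptions in higher dimension.

The article is arranged as follows.
Section 2 defines the Galois group scheme.
Section 3 constructs inverse branches of $\varphi^{m}$ which avoid the singularities of $A$, by adapting the method of Briend and Duval \cite{BD} and Guedj \cite{G}.
Section 4 contains the main technical result: a local meromorphic solution which is compatible with the inverse branches is rational (see Theorem \ref{extension}).
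Section 5 proves the density theorem. There we approximate a homoclinic orbit by periodic orbits, an idea used for multipliers in dimension one by Eremenko and van Strien \cite{ES} and by Ji and Xie \cite{JX}.
Section 6 treats multiplier rigidity.

\subsection{Conventions}
We fix a normal complex projective variety $X$ of dimension $n\geq1$, a very ample divisor $H$ defining $X\subset\PP^{N}$, and a morphism $\varphi:X\to X$ such that $\varphi^{*}H-H$ is ample.
Such a morphism is called int-amplified in \cite{Me}. It is finite and surjective, and we write $d$ for its degree.
From now on $q>1$ is a real number such that $\varphi^{*}H-qH$ is nef. Then $\varphi^{k*}H-q^{k}H$ is nef for all $k\geq0$.
Degrees of cycles are taken with respect to $H$. Distances, norms and volumes are taken with respect to the Fubini--Study form $\omega$.
We put $F:=\C(X)$, and for $A\in\GL_{r}(F)$ we put
\begin{equation*}
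A_{m}(x):=A(\varphi^{m-1}x)\cdots A(\varphi x)A(x).
\end{equation*}
The letter $C$ denotes positive constants which may change from line to line.

\section{The Galois group scheme}
This section contains the algebraic preliminaries. The construction of the Galois group is that of Picard--Vessiot theory \cite{PS}. Since $\varphi^{*}$ is not an automorphism of $F$, we include the proofs.

\subsection{Invariant divisors}
\begin{lemm}\label{divisors}
{\rm(1)} For an effective Weil divisor $P$, there is $C$ such that $\deg\varphi^{k}_{*}P\leq Cd^{k}q^{-k}$ for all $k$.

{\rm(2)} If $P$ is effective and $\varphi^{s*}P\leq P$ for some $s\geq1$, then $P=0$. In particular, every $\varphi^{*}$-invariant element of $F$ is constant.

{\rm(3)} Let $\cD$ be a finite set of prime divisors which contains all components of $\varphi^{-1}(D)$ for each $D\in\cD$. Then $\varphi$ permutes $\cD$, and each $D\in\cD$ satisfies $\varphi^{s*}D=eD$ for some $s\geq1$ and $e\geq2$.
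\end{lemm}
\begin{proof}
(1) Choose a member of some $|cH|$ containing $P$. Then
\begin{equation*}
\deg\varphi^{k}_{*}P=P\cdot(\varphi^{k*}H)^{n-1}\leq cH\cdot(\varphi^{k*}H)^{n-1}\leq cq^{-k}(\varphi^{k*}H)^{n}=cq^{-k}d^{k}H^{n}.
\end{equation*}
(2) For $k$ divisible by $s$ we have $\varphi^{k*}P\leq P$, and hence $d^{k}P\leq\varphi^{k}_{*}P$. So $P=0$ by (1). For the last assertion, take $P$ to be a polar divisor.

(3) The components of the sets $\varphi^{-1}(D)$ form a subset of $\cD$ which $\varphi$ maps onto $\cD$. So this subset is $\cD$, and $\varphi$ acts on it bijectively. Thus $\varphi^{s*}D=eD$ for some $s$, and $e\geq2$ by (2).
\end{proof}

\subsection{Galois groups and curvatures}
Let $A\in\GL_{r}(F)$. The rational map $(x,u)\mapsto(\varphi x,A(x)u)$ induces an endomorphism $\sigma$ of $R:=F\otimes_{\C}\C[\GL_{r}]$.
An ideal $I$ with $\sigma(I)\subset I$ is called a $\sigma$-ideal.
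We fix an ideal $I$ which is maximal among the proper $\sigma$-ideals. It is radical.
Let $\cP\subset X\times\GL_{r}$ be the closure of $\mathrm{Spec}(R/I)$, and let $\cP_{x}\subset\GL_{r}(\C)$ be its fiber over $x$.

\begin{defi}
The Galois group of $A$ is the algebraic group $G:=\{\gamma\in\GL_{r}(\C)\mid\cP\gamma=\cP\}$.
\end{defi}

\begin{pro}\label{torsor}
There is a nonempty Zariski open set $U\subset X$ with the following properties. The matrix $A$ is regular and invertible on $U$, the scheme $\cP$ is smooth over $U$, and each $\cP_{x}$ with $x\in U$ is a single coset $uG$. Moreover $A(x)\cP_{x}=\cP_{\varphi x}$ whenever $x,\varphi x\in U$.
\end{pro}
\begin{proof}
The ring $R$ is the union of the spaces $F\otimes V$, where $V\subset\C[\GL_{r}]$ is finite dimensional and stable under translations.
On such a space $\sigma$ preserves linear independence over $F$. Hence $\sigma(I)$ spans $I$, which means that $A(x)\cP_{x}=\cP_{\varphi x}$ for general $x$.

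Let $I'$ be the kernel of the homomorphism $F\otimes\C[\GL_{r}]\to R/I\otimes_{F}R/I$ given by $(u,u')\mapsto u^{-1}u'$. It is stable under $\varphi^{*}\otimes1$.
The reduced echelon basis of $I'\cap(F\otimes V)$ is unique, so it is fixed by $\varphi^{*}\otimes1$. Its coefficients are constant by Lemma \ref{divisors} (2).
Thus $I'$ defines the base change to $F$ of a closed subset $\Gamma\subset\GL_{r}(\C)$.
By Chevalley's theorem, $\cP\cap\cP\gamma$ dominates $X$ for all $\gamma$ in a dense subset of $\Gamma$.
For such $\gamma$, the sum of the ideals of $\cP$ and $\cP\gamma$ in $R$ is a proper $\sigma$-ideal. So $\cP\gamma=\cP$ by maximality.
Hence $\Gamma\subset G$, and the geometric generic fiber of $\cP$ is a single coset of $G$. This fiber is reduced, hence smooth. All these properties spread out to an open set.
\end{proof}

\begin{defi}
Let $U$ be as in Proposition \ref{torsor}.

{\rm(1)} The Galois group scheme $\cG\subset U\times\GL_{r}$ is the twisted form of $G$ with fibers
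\begin{equation*}
\cG_{x}:=\{g\in\GL_{r}(\C)\mid g\cP_{x}=\cP_{x}\}=uGu^{-1}\qquad(u\in\cP_{x}).
\end{equation*}

{\rm(2)} We write $\mathrm{Per}(U)$ for the set of periodic points whose whole orbit lies in $U$. The curvature at a point $x\in\mathrm{Per}(U)$ of exact period $m$ is $\psi(x):=A_{m}(x)$.
\end{defi}
By Proposition \ref{torsor} we have $\psi(x)\in\cG_{x}$. The next lemma turns information on $G$ into rational solutions.

\begin{lemm}\label{descent}
Let $L\subset\GL_{r}$ be an algebraic subgroup with $A\in L(F)$. Then we can choose $\cP\subset X\times L$, so that $G\subset L$.
If $L$ acts on a variety $T$ and $G$ fixes a point $y\in T$, then there is a rational map $\nu:X\dashrightarrow T$ with $\nu\circ\varphi=A\cdot\nu$.
\end{lemm}
\begin{proof}
The ideal of $L$ in $R$ is a $\sigma$-ideal, and we choose $I$ containing it.
The morphism $(x,u)\mapsto u\cdot y$ is constant on the fibers of the smooth surjection $\cP|_{U}\to U$. So it descends to $U$, and gives $\nu$.
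\end{proof}

\section{Inverse branches}
The purpose of this section is to produce many inverse branches of $\varphi^{m}$ whose orbits stay in a given Zariski open set. The matrix $A$ plays no role here.

We call a nonempty Zariski open set $U$ good if it satisfies three conditions: $Z:=X\setminus U$ is a hypersurface section; $U$ is smooth and $\varphi$ is \'etale on $U$; and $U$ misses $2N+1$ hyperplanes of $\PP^{N}$ in general position.
Every nonempty Zariski open set contains a good one. We fix a good $U$, and put
\begin{equation*}
Z_{l}:=\bigcup_{0\leq k\leq l}\varphi^{k}(Z),\qquad X^{\circ}:=X\setminus\bigcup_{l}Z_{l}.
\end{equation*}

\begin{defi}
An admissible branch of order $m$ on a connected open set $\Omega\subset U$ is a holomorphic map $h:\Omega\to U$ such that $\varphi^{m}\circ h=\mathrm{id}$ and $\varphi^{j}h(\Omega)\subset U$ for $0\leq j\leq m$.
\end{defi}
A composite of admissible branches is admissible. Distinct admissible branches of the same order on $\Omega$ have disjoint images.
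At a point $x\in X^{\circ}$ there are exactly $d^{m}$ germs of admissible branches of order $m$. Let $E_{m}(x)$ be the average of $\|D_{x}h\|^{2}$ over these germs. By change of variables and Lemma \ref{divisors} (1),
\begin{equation}\label{energy}
\int_{X^{\circ}}E_{m}\,\omega^{n}\leq Cd^{-m}\int_{X}\omega\wedge(\varphi^{m*}\omega)^{n-1}\leq Cq^{-m}.
\end{equation}

\subsection{Branches on balls}
\begin{pro}\label{balls}
For every $\varepsilon>0$ there is an integer $l\geq1$ with the following property.
Each $x\in X\setminus Z_{l}$ is the center of arbitrarily small coordinate balls $B$ with $\bar{B}\subset X\setminus Z_{l}$, for which there are sets $\cH_{m}$ $(m\geq l)$ of admissible branches of order $m$, defined on a ball containing $\bar{B}$, such that

{\rm(1)} $\#\cH_{m}\geq(1-\varepsilon)d^{m}$, and

{\rm(2)} for every $\delta>0$, all but $o(d^{m})$ elements $h\in\cH_{m}$ satisfy $\diam h(\bar{B})<\delta$.
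\end{pro}
We call such a ball $B$ an $\varepsilon$-ball.
\begin{proof}
Take coordinates at $x$ whose Euclidean metric agrees with $\omega$ at $x$, and let $B(\rho)$ be the ball of radius $\rho$.
Choose $\rho$ so small that $B(2\rho)\subset X\setminus Z_{l}$ and the two metrics differ by a factor at most $2$ on $B(2\rho)$.
Put $\rho_{k}:=\rho(1+1/k)$ and $B:=B(\rho/2)$.

Let $\cH_{l}$ consist of all $d^{l}$ admissible branches of order $l$ on $B(\rho_{l})$.
Suppose that $\cH_{k}$ is defined on $B(\rho_{k})$. Call $h\in\cH_{k}$ bad if $h(B(\rho_{k+1}))$ meets $Y:=\varphi(Z)$.
Over $X\setminus Y$ the map $\varphi$ is an unramified covering with total space in $U$. So each $h$ which is not bad has $d$ admissible lifts on $B(\rho_{k+1})$. These lifts form $\cH_{k+1}$.

If $h$ is bad, the hypersurface $h^{-1}(Y)\subset B(\rho_{k})$ meets $B(\rho_{k+1})$. By Lelong's inequality its volume is at least $C^{-1}(\rho/k^{2})^{2n-2}$.
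The sum of the hypersurfaces $h^{-1}(Y)$, for $h\in\cH_{k}$, is bounded above by the cycle $\varphi^{k}_{*}Y$.
By Lelong's monotonicity formula, the volume of this cycle in $B(2\rho)$ is at most $C\rho^{2n-2}\deg\varphi^{k}_{*}Y$.
These two constants depend only on $N$. By Lemma \ref{divisors} (1), the number of bad branches is therefore at most $Ck^{4n}d^{k}q^{-k}$, with $C$ independent of $x$, $\rho$, $k$ and $l$. Hence
\begin{equation*}
d^{-m}\#\cH_{m}\geq1-C\sum_{k\geq l}k^{4n}q^{-k},
\end{equation*}
which gives (1) for large $l$.

The complement of $2N+1$ hyperplanes in general position is hyperbolically embedded in $\PP^{N}$. So the holomorphic maps $B(\rho)\to U$ form a relatively compact family of maps to $\PP^{N}$ (see \cite{Ko}).
By compactness, for each $\delta>0$ there is $\eta>0$ such that $\int_{B(\rho)}\|Dh\|^{2}\omega^{n}<\eta$ implies $\diam h(\bar{B})<\delta$.
Now (2) follows from (\ref{energy}).
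\end{proof}

\subsection{Equidistribution}
On a resolution of $X$, the map $\varphi$ induces a rational map of topological degree $d$. Its $(n-1)$-st dynamical degree is at most $d/q$, by Lemma \ref{divisors} (1) and the birational invariance of dynamical degrees (see \cite{D}).
So the following result of Guedj \cite{G} applies. For a continuous function $\chi$ on $X$ and $x\in X^{\circ}$, put $\chi_{m}(x):=d^{-m}\sum_{\varphi^{m}y=x}\chi(y)$.

\begin{theo}\label{guedj}
There is a probability measure $\mu$ on $X$ with the following properties.

{\rm(1)} For a smooth volume form $\Theta$ of mass one on a resolution of $X$ and every continuous $\chi$, we have $\int\chi_{m}\Theta\to\int\chi\,d\mu$.

{\rm(2)} The measure $\mu$ gives no mass to proper algebraic subsets of $X$, or to proper analytic subsets of connected open subsets of $U$.
\end{theo}
\begin{proof}
See \cite{G}. It is proved there that quasi-plurisubharmonic functions on the resolution are integrable for this measure. This gives (2), because locally pluripolar sets are globally pluripolar by \cite{GZ}.
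\end{proof}
We write $J$ for the support of $\mu$.

\begin{lemm}\label{paths}
There is a subset $X^{g}\subset X^{\circ}$ of full Lebesgue measure with the following properties.

{\rm(1)} Any two points of $X^{g}$ are joined by a path in $X^{\circ}$ such that, for every $\delta>0$, all but $o(d^{m})$ of its $d^{m}$ lifts under $\varphi^{m}$ have diameter less than $\delta$.

{\rm(2)} For $x\in X^{g}$ and every continuous $\chi$, we have $\chi_{m}(x)\to\int\chi\,d\mu$.
\end{lemm}
\begin{proof}
Being joined by a path as in (1) is an equivalence relation on $X^{\circ}$.
By (\ref{energy}), the function $\sum_{m}E_{m}$ is integrable.
Consider a coordinate ball which is relatively compact in $U$. For almost every pair of its points, the segment $\gamma$ joining them misses all $Z_{l}$, since these sets have real codimension two. By Fubini's theorem, we also have $\int_{\gamma}\sum_{m}E_{m}<\infty$ for almost every pair.
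For such a segment, the average length of the lifts tends to zero by the Cauchy--Schwarz inequality.
So one equivalence class has full measure in this ball. As $U$ is connected, one class $X^{g}$ has full measure in $X$.

For $x,x'\in X^{g}$, the uniform continuity of $\chi$ gives $\chi_{m}(x)-\chi_{m}(x')\to0$. Integrating over $x'$ and using Theorem \ref{guedj} (1), we get (2).
\end{proof}

\begin{pro}\label{mixing}
Let $B$ be a $\frac12$-ball and let $\Omega$ be an open set with $\mu(\Omega)>0$. Then some admissible branch of positive order, defined near $\bar{B}$, maps $\bar{B}$ into $\Omega$.
\end{pro}
\begin{proof}
Suppose that $B'$ is an $\varepsilon$-ball and that $W$ is open with $\mu(W)>\varepsilon$.
Apply Lemma \ref{paths} (2) to a point of $B'\cap X^{g}$ and compare with Proposition \ref{balls}. We find admissible branches $h$ for which $h(\bar{B}')$ meets $W$ and has arbitrarily small diameter.

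Choose an open set $\Omega'\Subset\Omega$ and $0<\varepsilon<\mu(\Omega')$. Let $l$ correspond to $\varepsilon$, and choose an open set $W\Subset X\setminus Z_{l}$ with $\mu(W)>1/2$.
The set $\bar{W}$ is covered by finitely many $\varepsilon$-balls. By the first paragraph, some admissible branch maps $\bar{B}$ into one of them, say $B'$.
For the same reason, some admissible branch maps $\bar{B}'$ into $\Omega$. We take the composite.
\end{proof}

\begin{cor}\label{repelling}
Every nonempty Zariski open subset of $X$ contains a repelling periodic orbit.
\end{cor}
\begin{proof}
We may assume that the open set is $U$. Let $B$ be a $\frac12$-ball centered at a point of $J$. Proposition \ref{mixing} gives an admissible branch $g$ with $g(\bar{B})\subset B$.
It is a strict contraction for the Kobayashi metric of $B$, so its iterates converge uniformly to an attracting fixed point. This point is a repelling point of $\mathrm{Per}(U)$.
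\end{proof}

\section{The extension theorem}
In this section we pass from local analytic solutions to rational ones.
Let $U$ be good, and let $A\in\GL_{r}(F)$ be regular and invertible on $U$.
Let $\Omega\subset U$ be a connected open set and $\nu:\Omega\dashrightarrow\PP^{r-1}$ a meromorphic map.
If $h$ is a germ at $x$ of an admissible branch of order $m$ and $h(x)\in\Omega$, we define a meromorphic germ at $x$ by
\begin{equation*}
h^{*}\nu:=(A_{m}\circ h)\cdot(\nu\circ h).
\end{equation*}

\begin{theo}\label{extension}
Assume that $\mu(\Omega)>0$. Assume also that $h^{*}\nu=\nu$ for every $x\in\Omega\cap J$ and every admissible germ $h$ at $x$ with $h(x)\in\Omega$.
Then $\nu$ is the restriction of a rational map $X\dashrightarrow\PP^{r-1}$ which satisfies $\nu\circ\varphi=A\cdot\nu$.
\end{theo}
We prove this in two steps.

\subsection{Extension to a Zariski open set}
\begin{lemm}\label{continuation}
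Under the assumptions of Theorem \ref{extension}, there are $l$ and a meromorphic map $\tilde{\nu}$ on $X\setminus Z_{l}$ which agrees with $\nu$ on $\Omega\setminus Z_{l}$ and satisfies $\tilde{\nu}\circ\varphi=A\cdot\tilde{\nu}$.
\end{lemm}
\begin{proof}
Choose a continuous function $\chi:X\to[0,1]$ with compact support in $\Omega$ such that $\kappa:=\int\chi\,d\mu>0$. Put $\varepsilon:=\kappa/5$, and take $l$ as in Proposition \ref{balls}.
For $x\in X^{g}$ and a germ $\eta$ at $x$ of a meromorphic map to $\PP^{r-1}$, put
\begin{equation*}
w(x,\eta):=\liminf_{m\to\infty}\;d^{-m}\sum_{h}\chi(h(x)).
\end{equation*}
Here $h$ runs over the admissible germs of order $m$ at $x$ with $h(x)\in\Omega$ and $h^{*}\nu=\eta$.
By Lemma \ref{paths} (2), at most one germ $\eta$ at $x$ satisfies $w(x,\eta)>\kappa/2$. We make three observations.

(a) If $x,x'\in X^{g}$ and $w(x,\eta)>0$, then some germ $\eta'$ at $x'$ satisfies $w(x',\eta')\geq w(x,\eta)$.
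Indeed, join $x$ to $x'$ by a path $\gamma$ as in Lemma \ref{paths} (1). A lift of $\gamma$ which has small diameter and starts in the support of $\chi$ stays in $\Omega$. It therefore gives a meromorphic continuation of $h^{*}\nu$ along $\gamma$.
So $\eta$ continues along $\gamma$ to a unique germ $\eta'$. Each small lift which starts with the germ $\eta$ in the support of $\chi$ ends with $\eta'$. The inequality follows from the uniform continuity of $\chi$.

(b) Let $B$ be an $\varepsilon$-ball and $x,x'\in B\cap X^{g}$. If $w(x,\eta)>\varepsilon$, then $\eta$ extends meromorphically to $B$, and $w(x',\eta)\geq w(x,\eta)-\varepsilon$.
The proof is that of (a), with the branches in $\cH_{m}$ in place of the lifts of $\gamma$. These account for all but $\varepsilon d^{m}$ of the germs at $x$.

(c) Let $B_{0}\subset\Omega$ be an $\varepsilon$-ball centered at a point of $J$. It exists because $\mu(\Omega\setminus Z_{l})>0$.
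If $h\in\cH_{m}$ maps $B_{0}$ into $\Omega$, then $h^{*}\nu=\nu$ near the center by assumption, and hence on $B_{0}$.
Therefore $w(x,\nu)\geq\kappa-\varepsilon$ for $x\in B_{0}\cap X^{g}$.

By (c) and (a), each $x\in X^{g}$ carries a unique germ $\eta_{x}$ with $w(x,\eta_{x})\geq\kappa-\varepsilon$.
By (b), this germ extends to every $\varepsilon$-ball $B$ containing $x$. Since $\kappa-2\varepsilon>\kappa/2$, the germ of the extension at any $x'\in B\cap X^{g}$ is $\eta_{x'}$.
As $X^{g}$ is dense, these extensions glue to a meromorphic map $\tilde{\nu}$ on $X\setminus Z_{l}$. It agrees with $\nu$ on $B_{0}$, and hence on the connected set $\Omega\setminus Z_{l}$.

For every large $m$, some $h\in\cH_{m}$ maps $B_{0}$ into $\Omega$. Then $\tilde{\nu}\circ\varphi^{m}=A_{m}\cdot\tilde{\nu}$ on an open subset of $h(B_{0})$, and hence identically.
Comparing these identities for $m$ and $m+1$, and using $A_{m+1}=(A_{m}\circ\varphi)A$, we obtain $\tilde{\nu}\circ\varphi=A\cdot\tilde{\nu}$.
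\end{proof}

\subsection{Extension across divisors}
We use the following form of E.~E.~Levi's theorem (see \cite{S}).
Let $W\subset\C^{n-1}$ be a domain, and let $f$ be meromorphic on $\{0<|t|<\delta\}\times W$. Suppose that $f(\cdot,w)$ extends meromorphically to $t=0$ for all $w$ in a nonempty open subset of $W$. Then $f$ extends meromorphically to $\{|t|<\delta\}\times W$.

For a component $D$ of $Z_{l}$, let $D^{\circ}$ be the set of points of $D$ at which both $X$ and $Z_{l}$ are smooth. It is connected.
By Levi's theorem, if $\tilde{\nu}$ extends meromorphically across one point of $D^{\circ}$, then it extends across all of $D^{\circ}$.

\begin{lemm}\label{invariant}
If $\varphi^{s*}D=eD$ with $e\geq2$, then $\tilde{\nu}$ extends meromorphically across $D^{\circ}$.
\end{lemm}
\begin{proof}
Put $f:=\varphi^{s}$. It induces an int-amplified endomorphism of the normalization of $D$.
By Corollary \ref{repelling}, the map $f|_{D}$ has a repelling periodic orbit in $D^{\circ}$ which meets no polar divisor of $A_{s}^{\pm1}$ other than $D$. (If $n=1$, we take the point $D$ itself.)
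Replacing $s$ by a multiple, we obtain a fixed point $y\in D^{\circ}$ near which $A_{s}$ is holomorphic and invertible outside $D$.

Take coordinates $(t,w)$ at $y$ with $D=\{t=0\}$. Then $t\circ f=t^{e}u$ for a unit $u$, and after rescaling $t$ we have $u(y)=1$.
The map $\Psi:=(tu^{1/e},w\circ f)$ is biholomorphic near $y$, and $f\circ\Psi^{-1}(t,w)=(t^{e},w)$. Write
\begin{equation*}
\Psi^{-1}(t,w)=\bigl(t\exp\lambda(t,w),\ \beta(t,w)\bigr),\qquad\lambda(0,0)=0.
\end{equation*}
The map $\beta(0,\cdot)$ is the local inverse of $f|_{D}$, so it is a contraction for a suitable Hermitian norm.
We can therefore choose a small $\delta'>0$, and then a much smaller $\delta>0$, such that $|\lambda|\leq1/2$ and $|\beta|\leq\delta'$ on $K:=\{|t|\leq2\delta,\ |w|\leq\delta'\}$.

Let $W^{*}$ be a fixed small product of a punctured disc and a ball in these coordinates. We take $\delta'$ and $\delta$ small compared with $W^{*}$.
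The manifold $W^{*}$ is Stein and homotopy equivalent to a circle, so all line bundles on it are trivial.
Hence $\tilde{\nu}$ lifts to a holomorphic map $v:W^{*}\to\C^{r}$ whose zero set has codimension at least two. On $W^{*}\cap f^{-1}(W^{*})$ we have
\begin{equation}\label{lift}
v\circ f=b\,A_{s}v,
\end{equation}
where $b$ is holomorphic and has no zeros.

Fix $w_{0}$ with $|w_{0}|<\delta'$. For $|t|\leq\delta$ we define discs $\gamma_{j}(t)=(t\exp\lambda_{j}(t),\beta_{j}(t))$ by
\begin{equation*}
\gamma_{0}(t):=(t,w_{0}),\qquad\gamma_{j+1}(t):=\Psi^{-1}\bigl(t\exp(\lambda_{j}(t^{e})/e),\ \beta_{j}(t^{e})\bigr).
\end{equation*}
By induction, the argument of $\Psi^{-1}$ lies in $K$, and we have $|\lambda_{j}|\leq1$ and $|\beta_{j}|\leq\delta'$. By construction $f(\gamma_{j+1}(t))=\gamma_{j}(t^{e})$.

For $j\geq1$, the loops $\gamma_{j}(\{|t|=\delta\})$ lie in one compact subset of $\Psi^{-1}(K\setminus D)$ and are homotopic in $\Psi^{-1}(K\setminus D)$.
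So the mean of $\log|b\circ\gamma_{j}|$ over the circle $|t|=\rho$ equals $c_{j}+c\log\rho$, where $c_{j}$ is bounded and the winding number $c$ does not depend on $j$.
Let $M_{j}(\rho)$ be the mean of $\log\|v\circ\gamma_{j}\|$ over the same circle. Since $A_{s}$ has at most a pole along $D$, equation (\ref{lift}) gives
\begin{equation*}
M_{j}(\rho^{e})\leq M_{j+1}(\rho)+C\log(1/\rho)\qquad(0<\rho\leq\delta,\ j\geq0).
\end{equation*}
By compactness, we also have $M_{j}(\rho)\leq C$ for $\delta^{e}\leq\rho\leq\delta$ and all $j$. Iterating and summing a geometric series, we find
\begin{equation}\label{growth}
M_{0}(\rho)\leq C\log(1/\rho)\qquad(0<\rho\leq\delta).
\end{equation}

We may assume that the coordinate $v_{1}$ is not identically zero. Choose $w_{0}$ in the dense open set where $v_{1}(\cdot,w_{0})\not\equiv0$.
By Jensen's formula, the circle mean of $\log|v_{1}(\cdot,w_{0})|$ is a convex function of $\log(1/\rho)$, whose slope increases by at least one at each zero.
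By (\ref{growth}) there are only finitely many zeros near $t=0$. By convexity the mean is at least $-C\log(1/\rho)$.
So each ratio $(v_{i}/v_{1})(\cdot,w_{0})$ is holomorphic on a punctured disc, and the circle means of $\log^{+}|v_{i}/v_{1}|$ are $O(\log(1/\rho))$.
The submean inequality on the disc with center $t$ and radius $|t|/2$ now gives $|v_{i}/v_{1}|\leq|t|^{-C}$ for small $t$.
Thus these ratios are meromorphic at $t=0$, and Levi's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
Let $\cD$ be the set of components $D$ of $Z_{l}$ such that $\tilde{\nu}$ does not extend across $D^{\circ}$.
Let $D\in\cD$, and let $D'$ be a component of $\varphi^{-1}(D)$. Near a general point of $D'$, the map $\varphi$ has the form $(t,w)\mapsto(t^{e},w)$ in suitable coordinates.
If $D'\notin\cD$, then $\tilde{\nu}\circ\varphi=A\cdot\tilde{\nu}$ is meromorphic near this point, so $\tilde{\nu}$ is meromorphic near its image. This contradicts $D\in\cD$.
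Hence Lemma \ref{divisors} (3) applies to $\cD$, and Lemma \ref{invariant} shows that $\cD$ is empty.

So $\tilde{\nu}$ is meromorphic outside a subset of codimension at least two of the normal variety $X$. It is then meromorphic on $X$, and rational by Chow's theorem.
\end{proof}

\section{The density theorem}
We now prove the main result. Let $A\in\GL_{r}(F)$, and let $U$ be any good open set with the properties in Proposition \ref{torsor}. Such sets can be chosen arbitrarily small.

\begin{theo}\label{main}
The set $\{(x,\psi(x))\mid x\in\mathrm{Per}(U)\}$ is Zariski dense in $\cG$.
\end{theo}

Fix a $\frac12$-ball $B$ centered at a point of $J$, so small that $\cP$ has a holomorphic section $s$ near $\bar{B}$.
By Proposition \ref{mixing}, there is an admissible branch $g$ of some order $m_{0}\geq1$ with $g(\bar{B})\subset B$. Let $o$ be its fixed point. Consider the backward orbit
\begin{equation*}
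S:=\bigl\{\bigl(h(o),\,A_{m}(h(o))^{-1}s(o)\bigr)\bigm|m\geq0,\ h\text{ an admissible germ of order }m\text{ at }o\bigr\}\subset\cP.
\end{equation*}
By Proposition \ref{mixing}, the closure of the projection of $S$ to $X$ contains $J$.

\subsection{Density of the backward orbit}
\begin{pro}\label{backward}
If $\Phi\in\cO(B)\otimes\C[\GL_{r}]$ vanishes at all points of $S$ over $B$, then $\Phi$ vanishes on $\cP|_{B}$.
\end{pro}
Here $\cO$ denotes the sheaf of holomorphic functions.
\begin{proof}
Choose a finite dimensional subspace $V\subset\C[\GL_{r}]$, stable under translations, with $\Phi\in\cO(B)\otimes V$.
We regard $A$ as a system on $V$, by letting $A(x)$ send $P$ to $P(A(x)^{-1}\,\cdot\,)$.
For $x\in J\cap U$, let $\mathcal{N}_{x}\subset\cO_{x}\otimes V$ be the module of germs which vanish at all points of $S$ over some neighborhood of $x$.
Since $S\subset\cP$, its rank is at least $k_{0}:=\dim_{F}(I\cap(F\otimes V))$.

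Let $k$ be the maximum of these ranks, attained at $x_{1}$. Suppose that $k>k_{0}$.
Choose generically independent elements $P_{1},\ldots,P_{k}$ of $\mathcal{N}_{x_{1}}$. Choose a ball $\Omega\subset U$ around $x_{1}$ over which they are defined and vanish on $S$.
Their span is a meromorphic map $\nu$ from $\Omega$ to the Grassmannian of $k$-planes in $V$.

Let $x\in\Omega\cap J$, and let $h$ be an admissible germ of order $m$ at $x$ with $h(x)\in\Omega$.
The map $(z,u)\mapsto(hz,A_{m}(hz)^{-1}u)$ sends the points of $S$ near the fiber over $x$ into $S$. So the pull-backs of the $P_{i}$ under this map lie in $\mathcal{N}_{x}$. They span $h^{*}\nu$.
The $P_{i}$ themselves also lie in $\mathcal{N}_{x}$, and this module has rank at most $k$. Hence $h^{*}\nu=\nu$.

We apply Theorem \ref{extension} to the system $\bigwedge^{k}V$. It shows that $\nu$ comes from an $F$-subspace $V'\subset F\otimes V$ of dimension $k$ with $\sigma(V')\subset V'$.
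As $k>k_{0}$, the $\sigma$-ideal $I+RV'$ strictly contains $I$. So it contains $1$.
Express the elements of $V'$ in terms of the $P_{i}$ and clear denominators. We obtain an identity
\begin{equation*}
c=Q_{0}+\sum_{i=1}^{k}Q_{i}P_{i},\qquad0\neq c\in\cO_{x_{1}},\quad Q_{i}\in\cO_{x_{1}}\otimes\C[\GL_{r}],
\end{equation*}
in which $Q_{0}$ vanishes on $\cP$. Near $x_{1}$, the function $c$ therefore vanishes on the projection of $S$, and hence on $J$. This contradicts Theorem \ref{guedj} (2).

So $k=k_{0}$. Near the center of $B$, the element $\Phi$ is then a linear combination of elements of $I$ with meromorphic coefficients.
Thus $\Phi(x,s(x)\gamma)=0$ for all $\gamma\in G$ and all $x$ in an open subset of $B$, and hence for all $x\in B$.
\end{proof}

\subsection{Periodic orbits near homoclinic orbits}
\begin{proof}[Proof of Theorem \ref{main}]
The set $U$ is affine. Let $f$ be a regular function on $U\times\GL_{r}$ which vanishes at all $(x,\psi(x))$, and suppose that $f$ does not vanish on $\cG$.
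The points $x$ for which $f$ vanishes on $\cG_{x}$ form a proper analytic subset of $U$. Hence
\begin{equation*}
f_{0}(x,\gamma):=f\bigl(x,s(x)\gamma s(x)^{-1}\bigr)\qquad(x\in B,\ \gamma\in G)
\end{equation*}
is not identically zero. It belongs to the Banach space $H^{\infty}(B,W)$ of bounded holomorphic maps, for some finite dimensional subspace $W\subset\C[G]$ stable under translations. Put
\begin{gather*}
a(x):=s(x)^{-1}A_{m_{0}}(gx)s(gx)\in G,\qquad a_{k}(x):=a(x)a(gx)\cdots a(g^{k-1}x),\\
f_{k}(x,\gamma):=f_{0}(x,a_{k}(x)\gamma).
\end{gather*}

We claim that a subsequence of $f_{k}/\|f_{k}\|$ converges in $H^{\infty}(B,W)$.
Let $\ell(x)\in\GL(W)$ be the operator $P\mapsto P(a(x)\,\cdot\,)$. Define an operator $T$ on $H^{\infty}(B,\End W)$ by $(TM)(x):=M(gx)\ell(x)$. Then $f_{k}=(T^{k}1)f_{0}$.
Since $\ell^{-1}$ is bounded on $B$, there is $c>0$ with $\|f_{k}\|\geq c^{k}\|f_{0}\|$.
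Since $g(\bar{B})\subset B$, the operator $T$ is compact by Montel's theorem.
By the Riesz theory, $H^{\infty}(B,\End W)$ is the direct sum of two closed $T$-stable subspaces, where the first is finite dimensional and $T$ has spectral radius less than $c$ on the second.
Hence $f_{k}$ lies within distance $o(\|f_{k}\|)$ of a fixed finite dimensional subspace. This proves the claim. Let $f_{\infty}\neq0$ be the limit of such a subsequence.

Let $h$ be an admissible germ of order $m$ at $o$, such that $z:=h(o)$ lies in $B$ but not in the orbit of $o$.
For large $k$, the branch $h\circ g^{k}$ maps $\bar{B}$ into a small neighborhood of $z$. So it has a fixed point $x_{k}\in\mathrm{Per}(U)$, and $x_{k}\to z$.

The exact period of $x_{k}$ is $m+km_{0}$ when $k$ is large.
Indeed, fix a neighborhood of the orbit of $o$ whose closure misses $z$. There is $k_{1}$, independent of $k$, such that $\varphi^{j}x_{k}$ lies in this neighborhood for $m\leq j\leq m+(k-k_{1})m_{0}$.
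If the exact period were a proper divisor of $m+km_{0}$, one of these points would be $x_{k}$, which is impossible for large $k$.

Put $b(y):=s(y)^{-1}A_{m}(hy)s(hy)\in G$ for $y$ near $o$. Then
\begin{equation*}
\psi(x_{k})=s(x_{k})\,a_{k}(x_{k})\,b(g^{k}x_{k})\,s(x_{k})^{-1},
\end{equation*}
and so $f_{k}(x_{k},b(g^{k}x_{k}))=0$. Dividing by $\|f_{k}\|$ and passing to the limit, we obtain $f_{\infty}(z,b(o))=0$.
If $(z,u)$ is the point of $S$ given by $h$, then $b(o)=u^{-1}s(z)$.

Choose a nonzero $p\in\cO(B)$ which vanishes at the points of the orbit of $o$ in $B$, and lift $f_{\infty}$ to $\cO(B)\otimes\C[\GL_{r}]$.
We have shown that
\begin{equation*}
\Phi(z,u):=p(z)f_{\infty}(z,u^{-1}s(z))
\end{equation*}
vanishes at all points of $S$ over $B$. By Proposition \ref{backward} it vanishes on $\cP|_{B}$. So $f_{\infty}$ vanishes on $B\times G$, a contradiction.
\end{proof}

\subsection{Curvature criteria}
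The first corollary is the analogue of Grothendieck's conjecture. It is also a Liv\v{s}ic theorem in the algebraic category.

\begin{cor}\label{groth}
Assume one of the following conditions.

{\rm(1)} We have $\psi(x)=1$ on every periodic orbit contained in some nonempty Zariski open set.

{\rm(2)} The triple $(X,\varphi,A)$ has a flat projective model over a ring of $S$-integers of a number field, and $A$ is regular and invertible on a nonempty open subscheme $\mathcal{U}$ of this model. For infinitely many primes $\mathfrak{p}$, the product of $A$ along every periodic orbit in $\mathcal{U}(\overline{k(\mathfrak{p})})$ is $1$.

Then there is $Y\in\GL_{r}(F)$ with $Y\circ\varphi=AY$.
\end{cor}
\begin{proof}
In case (1), Theorem \ref{main} gives $G=\{1\}$. We apply Lemma \ref{descent} to the action of $\GL_{r}$ on itself.

Consider case (2). The fixed locus of $\varphi^{m}$ contains no curve, because $\varphi^{m*}H-H$ is ample. So periodic points are algebraic.
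A periodic orbit in $\mathcal{U}(\C)$ reduces to a periodic orbit in $\mathcal{U}$ modulo almost all primes. Its curvature is therefore congruent to $1$ modulo infinitely many primes, and (1) holds.
\end{proof}

\begin{cor}
The group $G$ is finite if and only if the curvatures have bounded order. It is unipotent if and only if all curvatures are unipotent.
\end{cor}
\begin{proof}
The conditions $\gamma^{k}=1$ and $(\gamma-1)^{r}=0$ are closed and invariant under conjugation, so Theorem \ref{main} applies. A complex algebraic group of finite exponent is finite.
\end{proof}

We call $A$ irreducible if it preserves no rational family of subspaces of dimension $k$ with $0<k<r$.
\begin{cor}\label{traces}
Let $A,A'\in\GL_{r}(F)$, with $A$ irreducible. Suppose that their curvatures have the same trace on every periodic orbit contained in some nonempty Zariski open set. Then $(T\circ\varphi)A=A'T$ for some $T\in\GL_{r}(F)$.
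\end{cor}
\begin{proof}
Let $G\subset\GL_{r}\times\GL_{r}$ be the Galois group of $A\oplus A'$. Its two representations have the same character by Theorem \ref{main}. The first is irreducible by Lemma \ref{descent}, so they are isomorphic.
An isomorphism is a fixed point of $G$ for the action $(\gamma,\gamma')\cdot T=\gamma'T\gamma^{-1}$ on $\GL_{r}$. We apply Lemma \ref{descent} again.
\end{proof}

\begin{ex}
Let $X=(\PP^{1})^{n}$ and $\varphi(x_{1},\ldots,x_{n})=(x_{1}^{k_{1}},\ldots,x_{n}^{k_{n}})$ with all $k_{i}\geq2$. Then $Y\circ\varphi=AY$ is a Mahler system in $n$ variables.
Its Galois group scheme is the Zariski closure of the curvatures at the points of $\mathrm{Per}(U)$ whose coordinates are roots of unity. No condition on the singularities of the system is needed.
\end{ex}

\section{Multiplier rigidity}
In this last section $X$ is smooth. We apply Theorem \ref{main} to a system built from the derivatives of $\varphi$.

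\subsection{Statement}
A first order deformation $\varphi_{t}$ of $\varphi$ over $\C[t]/(t^{2})$ is given by a section $\dot{\varphi}\in H^{0}(X,\varphi^{*}T_{X})$.
It is called trivial if $\dot{\varphi}=\xi\circ\varphi-D\varphi\cdot\xi$ for some $\xi\in H^{0}(X,T_{X})$.
A periodic point $x$ of exact period $m$ is called simple if $1$ is not an eigenvalue of $D_{x}\varphi^{m}$. It then deforms uniquely to a fixed point $x_{t}$ of $\varphi_{t}^{m}$, and we put
\begin{equation*}
\tau_{x}(\dot{\varphi}):=\frac{d}{dt}\Big|_{t=0}\tr D_{x_{t}}\varphi_{t}^{m}.
\end{equation*}

\begin{theo}\label{rigid}
Assume the following two conditions.

{\rm(a)} The map $\varphi$ preserves no rational subbundle of $T_{X}$ of rank $k$ with $0<k<n$.

{\rm(b)} The map $\varphi$ preserves no rational connection on $T_{X}$.

If $\tau_{x}(\dot{\varphi})=0$ on every simple periodic orbit contained in some nonempty Zariski open set, then $\dot{\varphi}$ is trivial.
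\end{theo}

\begin{cor}
Let $\varphi$ be an endomorphism of $\PP^{n}$ of degree at least two satisfying {\rm(a)} and {\rm(b)}. Then the traces of the multiplier matrices at finitely many periodic points form a system of local coordinates on a transversal to the conjugacy class of $\varphi$.
\end{cor}
\begin{proof}
The space of endomorphisms is smooth at $\varphi$, with tangent space $H^{0}(\varphi^{*}T_{\PP^{n}})$. By Theorem \ref{rigid}, the common kernel of the linear forms $\tau_{x}$ is the tangent space to the conjugacy class. So these forms span the cotangent space of a transversal.
\end{proof}

\begin{rem}\label{pcf}
Condition (b) holds unless $\varphi$ is postcritically finite.
Indeed, suppose that there is an invariant connection, and let $\mathcal{Q}$ be the finite set of polar divisors of the induced connection on $\det T_{X}$.
The pull-back of a regular connection on $\det T_{X}$ has a pole along a prime divisor exactly when the map is ramified along it.
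Suppose that $D$ is ramified or lies in $\mathcal{Q}$, and that $\varphi(D)\notin\mathcal{Q}$. Then $D$ is ramified, and so all components of all $\varphi^{-k}(D)$, $k\geq0$, lie in $\mathcal{Q}$.
By Lemma \ref{divisors} (3), the divisor $\varphi(D)$ is one of them, a contradiction. Hence $\mathcal{Q}$ contains all forward images of the ramification divisor.
\end{rem}

\begin{rem}\label{line}
For $X=\PP^{1}$ condition (a) is empty, and (b) fails only for power, Chebyshev and Latt\`es maps.
To see this, take an invariant connection, with a pole of order $k_{x}$ at $x$. The divisor $\sum\max(k_{x}-1,0)x$ is invariant under $\varphi^{*}$, so all poles are simple by Lemma \ref{divisors} (2).
The residues then give a function $\theta$, equal to $1$ outside a finite set, with
\begin{equation}\label{angles}
\theta(x)=\deg_{x}(\varphi)\,\theta(\varphi x).
\end{equation}
If $y$ has an infinite backward orbit, then $1/\theta(y)$ is a positive integer. Otherwise $y$ is periodic and totally ramified, so $\theta(y)=0$.
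Thus $\varphi$ is a self-covering of the orbifold with weights $1/\theta$. These are the maps listed above, and they are postcritically finite (see \cite{Mi}).
\end{rem}

\begin{ex}
Let $f$ be a rational function of degree at least two which is not postcritically finite. Let $\varphi$ be the induced endomorphism of $\mathrm{Sym}^{n}\PP^{1}=\PP^{n}$. It satisfies (b) by Remark \ref{pcf}.
On $(\PP^{1})^{n}$, the tangent system of $f\times\cdots\times f$ is a sum of $n$ systems of rank one. They are pairwise inequivalent, since the orders of an equivalence along the divisors $x_{i}=\mathrm{const}$ would give a solution of (\ref{angles}) for $f$.
So every invariant subbundle is a sum of some of them, and symmetry gives (a).

Having an invariant subbundle of given rank and degree at most a given bound is a closed condition on $\varphi$. Postcritical finiteness is also a countable union of closed conditions. Hence a very general endomorphism of $\PP^{n}$ of any degree at least two satisfies (a) and (b).
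\end{ex}

\subsection{Proof}
Put $E:=\C^{n}$. Let $L$ be the linear algebraic group of affine transformations of $E\oplus\End E$ of the form
\begin{equation*}
\gamma:(\xi,\eta)\longmapsto\bigl(\Lambda\xi+v,\ \Lambda\eta\Lambda^{-1}+Q\xi+M\bigr),
\end{equation*}
where $\Lambda\in\GL(E)$, $v\in E$, $Q\in\mathrm{Hom}(E,\End E)$ and $M\in\End E$.
We have $L=\GL(E)\ltimes L_{u}$, where $L_{u}=\{\Lambda=1\}$ is unipotent.
If $1-\Lambda$ is invertible, put $\xi_{0}:=(1-\Lambda)^{-1}v$ and
\begin{equation*}
\tau(\gamma):=\tr\bigl(\Lambda(Q\xi_{0}+M)\bigr).
\end{equation*}
For every point $j$ of $\{\xi_{0}\}\times\End E$ we have $\gamma j-j\in\End E$ and $\tau(\gamma)=\tr(\Lambda(\gamma j-j))$. Hence $\tau$ is invariant under conjugation in $L$.

Choose \'etale coordinates on a Zariski open subset of $X$. They identify the $1$-jets of vector fields at each point with $E\oplus\End E$.
Near a point $x$ where $\varphi$ is \'etale, write $\varphi_{t}=(\mathrm{id}+t\beta)\circ\varphi$, where $\beta$ is a vector field near $\varphi x$. For every vector field $\xi$ near $x$ we have
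\begin{equation}\label{conjugation}
\varphi_{t}\circ(\mathrm{id}+t\xi)=\bigl(\mathrm{id}+t(\varphi_{*}\xi+\beta)\bigr)\circ\varphi.
\end{equation}
On $1$-jets, the map $\xi\mapsto\varphi_{*}\xi+\beta$ is an element $A(x)\in L$ with $\Lambda=D_{x}\varphi$ and $v=\dot{\varphi}(x)$. This defines $A\in L(F)$. Let $G\subset L$ be its Galois group.

\begin{lemm}\label{tau}
The function $\tau$ vanishes at every element of $G$ where it is defined.
\end{lemm}
\begin{proof}
Let $x\in\mathrm{Per}(U)$ be simple of exact period $m$, and put $\gamma:=\psi(x)$. Choose a vector field $\xi$ near $x$ with value $\xi_{0}$, and let $j$ be its $1$-jet. By (\ref{conjugation}),
\begin{equation*}
(\mathrm{id}-t\xi)\circ\varphi_{t}^{m}\circ(\mathrm{id}+t\xi)=(\mathrm{id}+t\zeta)\circ\varphi^{m},
\end{equation*}
where the $1$-jet of $\zeta$ is $\gamma j-j$. The right hand side fixes $x$ and has derivative $(1+t(\gamma j-j))\Lambda$ there. So $\tau_{x}(\dot{\varphi})=\tau(\psi(x))$.
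For $U$ small enough, the regular class function $\det(1-\Lambda)^{2}\tau$ on $L$ therefore vanishes at all curvatures. By Theorem \ref{main} it vanishes on $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $\bar{G}$ be the image of $G$ in $\GL(E)$. By (a) and Lemma \ref{descent}, it acts irreducibly, so it is reductive.
By Corollary \ref{repelling} it contains an element with $|\det|>1$. Hence the center of its Lie algebra contains an element of nonzero trace.
The average of this element over the component group commutes with $\bar{G}$, and is a nonzero scalar by Schur's lemma. Thus $\bar{G}$ contains all scalars.

The inverse image of the scalars in $G$ is a connected solvable normal subgroup, with unipotent radical $G_{u}:=G\cap L_{u}$. Each of its maximal tori is a maximal torus of $\C^{*}\ltimes L_{u}$.
Replacing $\cP$ by a translate, we may conjugate $G$ so that it contains the torus $\C^{*}\subset\GL(E)\subset L$.
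The centralizer of this torus in $G$ is $G_{c}:=G\cap\{v=0,\ Q=0\}$. By conjugacy of maximal tori, $G=G_{u}G_{c}$. In particular $G_{c}$ maps onto $\bar{G}$.

The torus acts on $v$, $M$ and $Q$ with the weights $1$, $0$ and $-1$. Accordingly
\begin{equation*}
\mathrm{Lie}\,G_{u}=\mathfrak{n}_{1}\oplus\mathfrak{n}_{0}\oplus\mathfrak{n}_{-1},\qquad\mathfrak{n}_{1}\subset E,\quad\mathfrak{n}_{0}\subset\End E,\quad\mathfrak{n}_{-1}\subset\mathrm{Hom}(E,\End E).
\end{equation*}
Let $M_{0}\in\mathfrak{n}_{0}$, and let $\gamma\in G_{c}$ be such that $1-\Lambda$ is invertible. By Lemma \ref{tau},
\begin{equation*}
\tr(\Lambda M_{0})=\tau(\exp(M_{0})\gamma)-\tau(\gamma)=0.
\end{equation*}
After multiplying by scalars, we see that $\tr(\Lambda M_{0})=0$ for all $\Lambda\in\bar{G}$. By Burnside's theorem $\bar{G}$ spans $\End E$, so $\mathfrak{n}_{0}=0$.
The bracket of $Q\in\mathfrak{n}_{-1}$ and $v\in\mathfrak{n}_{1}$ is $Qv\in\mathfrak{n}_{0}$, so it vanishes. The subspace $\mathfrak{n}_{1}$ is stable under $\bar{G}$, so it is $E$ or $0$.

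Suppose that $\mathfrak{n}_{1}=E$. Then $\mathfrak{n}_{-1}=0$, so $G\subset\{Q=0\}$. The linear parts of the elements of $G$ then preserve a complement to $\End E$ in $E\oplus\End E$.
By Lemma \ref{descent}, the projection from $1$-jets of vector fields to $T_{X}$ has an invariant rational splitting. This is an invariant connection, which contradicts (b).

Hence $\mathfrak{n}_{1}=0$. Then $G\subset\{v=0\}$, so $G$ fixes a point for the affine action of $L$ on $E$.
By Lemma \ref{descent} there is a rational vector field $\xi$ with
\begin{equation*}
\xi\circ\varphi=D\varphi\cdot\xi+\dot{\varphi}.
\end{equation*}
Since $D\varphi$ and $\dot{\varphi}$ are regular, the polar divisor $P$ of $\xi$ satisfies $\varphi^{*}P\leq P$. By Lemma \ref{divisors} (2) we have $P=0$. So $\xi$ is regular, and $\dot{\varphi}$ is trivial.
\end{proof}

\end{document}
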